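\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Tb}{\overline{\mathcal{T}}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\PML}{\mathcal{PML}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\diam}{\mathrm{diam}}

\begin{document}
\title[Weil-Petersson geodesics and the Teichm\"uller flow]{Weil-Petersson geodesics in the curve graph and the Teichm\"uller flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a surface of genus $g$ with $m$ punctures and $3g-3+m\geq 2$, we conjugate the Teichm\"uller flow into the Weil-Petersson flow on the set of all quadratic differentials with uniquely ergodic vertical and horizontal laminations. The conjugacy is Borel, in general cannot be made continuous, and restricts to a homeomorphism between the birecurrent sets of the two flows. A generic invariant probability measure for the Weil-Petersson flow is ergodic and corresponds to an infinite measure for the Teichm\"uller flow. The Liouville measure and the Masur-Veech measure correspond to mutually singular measures. The main step is to show that Weil-Petersson geodesics project to uniform unparametrized quasi-geodesics in the curve graph of every nonannular subsurface.
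\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $S$ be an oriented surface of genus $g$ with $m$ punctures whose \emph{complexity} $\xi(S)=3g-3+m$ is at least two. The Teichm\"uller metric and the Weil-Petersson metric on the Teichm\"uller space $\T(S)$ have geodesic flows $\Phi^t_\T$ and $\Phi^t_{WP}$. These act on unit cotangent bundles $\tilde\Q(S)$ and $\tilde\Q_{WP}(S)$, and on their quotients $\Q(S)$ and $\Q_{WP}(S)$ by the mapping class group $\Mod(S)$. The second flow is incomplete.

A Teichm\"uller geodesic is determined by its vertical and horizontal measured laminations. Brock, Masur and Minsky \cite{BMM10} attached \emph{ending laminations} to Weil-Petersson geodesics, and they showed in \cite{BMM11} that in the thick part of $\T(S)$ the geodesics of the two metrics fellow travel. Hamenst\"adt \cite{H15} turned this into a comparison of flows, in the following sense.

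\begin{definition}
A \emph{conjugacy} of $\Phi^t_\T$ into $\Phi^t_{WP}$ on an invariant set is an injective map $\Lambda$ with $\Lambda(\Phi_\T^tq)=\Phi_{WP}^{\tau(q,t)}\Lambda(q)$, where each $\tau(q,\cdot)$ is an increasing homeomorphism of $\mathbb R$ fixing $0$.
\end{definition}

Her main theorem gives a measurable conjugacy on a set of orbits which make linear progress in the curve graph. This set has full mass for every invariant probability measure, and the conjugacy induces a continuous injection $\Theta$ from the invariant probability measures of $\Phi^t_\T$ to those of $\Phi^t_{WP}$. The image of $\Theta$ contains the Liouville measure and misses a certain nonergodic measure. Whether it misses an ergodic measure is left open in \cite{H15}.

We remove every recurrence assumption from the conjugacy. Call a lamination \emph{uniquely ergodic} if it is minimal, fills $S$, and carries only one transverse measure up to scale. Let $\E\subset\Q(S)$ be the set of differentials whose vertical and horizontal laminations are uniquely ergodic, and let $\tilde\E\subset\tilde\Q(S)$ be its preimage. By Masur's criterion \cite{M92}, $\E$ contains every orbit which returns to a compact set in both time directions. A point is \emph{birecurrent} if it lies in its own $\alpha$-limit set and in its own $\omega$-limit set.

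\begin{theo}\label{main}
\begin{enumerate}
\item There is a Borel conjugacy $\Lambda:\E\to\Q_{WP}(S)$ which sends each Teichm\"uller geodesic to a Weil-Petersson geodesic with the same ending laminations.
\item $\Lambda$ maps the set of birecurrent points of $\Phi^t_\T$ homeomorphically onto the set of birecurrent points of $\Phi^t_{WP}$.
\item $\Lambda$ induces the map $\Theta$. The ergodic measures which are not in the image of $\Theta$ form a dense $G_\delta$ in the space of $\Phi^t_{WP}$-invariant probability measures.
\item The image under $\Theta$ of the Masur-Veech measure is singular with respect to the Liouville measure.
\end{enumerate}
\end{theo}

For the once punctured torus it was conjectured in \cite{H15} that the two measures in (4) agree. Gadre \cite{G20} proved singularity in that case.

The domain in (1) cannot in general be enlarged to all pairs of minimal filling laminations. Indeed, Brock and Modami \cite{BMo15} found recurrent Weil-Petersson rays whose ending lamination is not uniquely ergodic. Pair such a lamination with that of a pseudo-Anosov class. The pair belongs to uncountably many Teichm\"uller geodesics, but by \cite{BMM10} to only one Weil-Petersson geodesic. The regularity in (1) cannot be improved to continuity either.

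\begin{theo}\label{sharp}
If $S$ is closed and $g\geq3$, then there are two nonasymptotic Weil-Petersson rays with the same uniquely ergodic ending lamination. No continuous map $\tilde\E\to\tilde\Q_{WP}(S)$ preserves ending laminations.
\end{theo}

Masur and Minsky \cite{MM99} showed that Teichm\"uller geodesics project to unparametrized quasi-geodesics in the curve graph. The same question for Weil-Petersson geodesics is raised in Section 2 of \cite{H15}, and Theorem \ref{main} rests on a positive answer. Write $d_Y$ for the distance between projections to the curve graph of a subsurface $Y$, and $\overline{\T(S)}$ for the Weil-Petersson completion.

\begin{theo}\label{hier}
There is a number $C=C(S)$ such that the following holds for every geodesic $[x,y]$ in $\overline{\T(S)}$ and every connected essential subsurface $Y\subseteq S$ with $\xi(Y)\geq1$.
\begin{enumerate}
\item $d_Y(x,z)+d_Y(z,y)\leq d_Y(x,y)+C$ for all $z\in[x,y]$.
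\item If $Y\neq S$ and $d_Y(x,y)>C$, then $[x,y]$ passes within distance $C$ of the stratum where $\partial Y$ is pinched.
\end{enumerate}
\end{theo}

Control of this kind was known in complexity at most three \cite{BrM08}, for bounded combinatorics \cite{BMM11}, and for the narrow geodesics of Modami \cite{Mo15}. Theorem \ref{hier} implies that any two distinct minimal filling laminations are the ending laminations of a biinfinite Weil-Petersson geodesic (Proposition \ref{visible}). Earlier visibility results concern recurrent rays \cite{BMM10} and rays asymptotic to certain strata \cite{MMo20}. We make no claim about annuli, and we do not show in (2) that $\partial Y$ becomes arbitrarily short.

The proof of Theorem \ref{hier} is an induction on complexity. Negative curvature bounds the time a geodesic spends in the thick part by its progress in the curve graph. In the thin part the geodesic follows strata, where the induction hypothesis applies. The difficulty is that the errors add up each time the stratum changes. Convexity of the distance to a stratum shows that they stay bounded until the subsurfaces with large projection fill $S$. Once they fill, the geodesic has made definite progress.

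Section \ref{thick} treats the thick part, and Section \ref{curve} proves Theorem \ref{hier}. The conjugacy is built in Section \ref{conj}, and Theorem \ref{sharp} is proved in Section \ref{discont}. Parts (3) and (4) of Theorem \ref{main} are the subject of Sections \ref{meas} and \ref{liou}.

{\bf Notation:} From now on $\T=\T(S)$, and $d$ is the Weil-Petersson distance. Geodesics in $\T$ and $\Tb$ are Weil-Petersson geodesics unless stated otherwise. A constant is \emph{uniform} if it depends only on $S$.

\section{Convex sets and the thick part}\label{thick}

In this section we collect background and show that time spent in the thick part forces progress in the curve graph.

The following facts can be found in \cite{DW03,W03,W08}. The space $\Tb$ is complete and ${\rm CAT}(0)$. The interior of a geodesic lies in a single open stratum, which is $\T$ if the geodesic meets $\T$. For a multicurve $\sigma$, the set $\Tb_\sigma$ of surfaces on which $\sigma$ is pinched is closed and convex. It is the metric product of the completed Teichm\"uller spaces of the components of $S-\sigma$. The function
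\[\rho_\sigma=d(\cdot,\Tb_\sigma)\]
is convex, and $\rho_\sigma\leq(2\pi\ell_\sigma)^{1/2}$, where $\ell$ denotes hyperbolic length. The length $\ell_\mu$ of a measured lamination $\mu$ is smooth and strictly convex along geodesics in $\T$. The set $\T_\epsilon$ of surfaces of systole at least $\epsilon$ has compact quotient. Hence it has positive distance from $\Tb-\T$, and near it the curvature is bounded above by a negative constant.

A \emph{domain} is a component $Y$ of the complement of a possibly empty multicurve, with $\xi(Y)\geq1$. It is \emph{proper} if $Y\neq S$. A multicurve \emph{cuts} $Y$ if it cannot be isotoped off $Y$; it then has a projection to the curve graph $\C(Y)$ \cite{MM00}. For $x\in\Tb$ choose a Bers pants decomposition $P(x)$ and a curve $\Upsilon(x)\in P(x)$. The projection of $x$ to $\C(Y)$ is that of $P(x)$ if $Y$ is proper, and is $\Upsilon(x)$ if $Y=S$. For points or multicurves $a,b$, let $d_Y(a,b)$ be the diameter of the union of their projections. The notation $\diam_Y$ is similar. The \emph{shadow} of a subset of $\Tb$ is its image under $\Upsilon$.

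The graphs $\C(Y)$ are hyperbolic \cite{MM99}. There is a uniform $M\geq1$ with $\rho_{P(x)}(x)\leq M$ for all $x$ and with the following properties.
\begin{enumerate}
\item[(P1)] $d_Y(x,y)\leq Md(x,y)+M$. If $\sigma$ cuts $Y$, then $d_Y(x,\sigma)\leq M\rho_\sigma(x)+M$. If $\sigma,\sigma'$ are disjoint and cut $Y$, then $d_Y(\sigma,\sigma')\leq M$.
\item[(P2)] For each $K$ there is $D(K)$ such that $d(x,y)\leq D(K)$ whenever $d_Y(x,y)\leq K$ for all domains $Y$, and $\rho_\sigma(x)\leq D(K)$ whenever $d_Y(x,\sigma)\leq K$ for all domains $Y$ cut by $\sigma$.
\item[(P3)] If $Y$ is proper and $d_Y(x,y)>M$, then every geodesic in $\C(S)$ from $\Upsilon(x)$ to $\Upsilon(y)$ has a vertex which does not cut $Y$.
\item[(P4)] If $\partial Y$ cuts $Z$ and $\partial Z$ cuts $Y$, then $\min\{d_Y(a,\partial Z),d_Z(a,\partial Y)\}\leq M$ for every point $a$ and for every curve $a$ which cuts both domains.
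\end{enumerate}
The first two follow from Brock's quasi-isometry with the pants graph \cite{B03} and the distance formula \cite{MM00}; see \cite{BM08} for the distance to a product region. Property (P3) is the bounded geodesic image theorem \cite{MM00}, which also holds for annuli, and (P4) is Behrstock's inequality \cite{Be06}. For a point of $\Tb_\sigma$, projections to domains in a component $W$ of $S-\sigma$ can be computed from its $W$-factor, up to uniform error.

The next two lemmas replace the ruled surface arguments of \cite{BMM10} and \cite[Section 3]{H15}.

\begin{lemma}\label{riccati}
For every $\epsilon>0$ there is $\kappa>0$ with the following property. Let $\gamma$ be a geodesic in $\T$, let $A\subset\Tb$ be closed and convex, and put $f(t)=d(\gamma(t),A)$. Then $f''\geq\kappa(1-(f')^2)$ at almost every $t$ with $\gamma(t)\in\T_\epsilon$ and $f(t)\geq\epsilon$.
\end{lemma}
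\begin{proof}
Choose $b<\epsilon$ and $k>0$ so that the $2b$-neighborhood of $\T_\epsilon$ lies in $\T$ and has curvature at most $-k^2$. Let $p$ be the point at distance $b$ from $z=\gamma(t)$ on the shortest segment to $A$. Let $H$ be a small hypersurface swept out by geodesics through $p$ orthogonal to this segment. It supports the convex set $\{d(\cdot,A)\leq f(t)-b\}$ at $p$. So near $z$ we have $d(\cdot,A)\geq f(t)-b+d(\cdot,H)$, with equality at $z$. The second fundamental form of $H$ vanishes at $p$. By Riccati comparison, the Hessian of $d(\cdot,H)$ at $z$ is at least $\kappa=k\tanh(kb)$ on the orthogonal complement of the gradient.
\end{proof}

Since $f$ is convex, this inequality may be integrated.

\begin{lemma}\label{nested}
Let $\epsilon,\kappa$ be as above, let $\gamma$ be a geodesic segment in $\T$, and let $A\subset A'$ be nonempty closed convex sets. Let $t,t'$ be minimum points of $d(\gamma(\cdot),A)$ and $d(\gamma(\cdot),A')$. The set of $s$ between $t$ and $t'$ with $\gamma(s)\in\T_\epsilon$ and $d(\gamma(s),A')\geq\epsilon$ has measure at most $4/\kappa$.
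\end{lemma}
\begin{proof}
Suppose not, and assume $t<t'$. Choose $s$ in the set so that it has measure at least $2/\kappa$ on either side of $s$. The derivative of $f=d(\gamma(\cdot),A)$ is nonnegative after $t$. If $f'(s)\leq3/4$, then Lemma \ref{riccati} gives $f'(s)\geq7/8$. So $f'(s)>3/4$. Likewise $d(\gamma(\cdot),A')$ has derivative less than $-3/4$ at $s$. Hence the directions from $\gamma(s)$ to its nearest points $p\in A$ and $p'\in A'$ form an angle greater than $\pi/2$. But $p\in A'$, so the triangle $\gamma(s),p,p'$ has angle at least $\pi/2$ at $p'$. This is impossible in a ${\rm CAT}(0)$ space.
\end{proof}

\begin{proposition}\label{thicktime}
For every $\epsilon>0$ there is $C$ with the following property. Let $\gamma$ be a geodesic segment in $\T$ and let $p,q\in\Tb$. Between the nearest point projections of $p$ and $q$, the segment spends time at most $C(d_S(p,q)+1)$ in $\T_\epsilon$.
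\end{proposition}
\begin{proof}
Let $c_0=\Upsilon(p),\dots,c_n=\Upsilon(q)$ be a geodesic in $\C(S)$. Choose $p'\in\Tb_{c_0}$ and $q'\in\Tb_{c_n}$ within distance $M$ of $p$ and $q$. This moves the projections by at most $M$. Now apply Lemma \ref{nested} to each inclusion in
\[\{p'\}\subset\Tb_{c_0}\supset\Tb_{c_0\cup c_1}\subset\Tb_{c_1}\supset\dots\subset\Tb_{c_n}\supset\{q'\},\]
with $\epsilon$ replaced by the minimum of $\epsilon$ and $d(\T_\epsilon,\Tb-\T)$.
\end{proof}

\begin{corollary}\label{follow}
For every $\epsilon>0$ there is $C$ such that if $[x,y]\subset\T_\epsilon$ and $p,q\in\Tb$, then all of $[x,y]$ except for a set of length at most $C(d_S(x,p)+d_S(y,q)+1)$ lies within distance $\epsilon$ of $[p,q]$.
\end{corollary}
\begin{proof}
Proposition \ref{thicktime} bounds the distances from $x$ and $y$ to the projections of $p$ and $q$. Between these projections, apply Lemma \ref{nested} to $\{p\}\subset[p,q]\supset\{q\}$.
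\end{proof}

Call a segment an \emph{$R$-piece} if there is a curve $c$ with $\rho_c\leq R$ on all of it.

\begin{lemma}\label{limit}
For every $D$ there is $\epsilon>0$ such that every segment of length at most $D$ in $\T-\T_\epsilon$ is a $1$-piece.
\end{lemma}
\begin{proof}
We use Wolpert's geodesic limit theorem \cite{W03}, in the form of \cite[Theorem 4.5]{Mo15} (see also \cite[Section 2]{MMo20}). For a sequence of segments of fixed length, it provides a subsequence, a finite partition of the parameter interval, and a possibly empty multicurve $\tau$. On each interval of the partition the segments, moved by suitable mapping classes, converge to an arc with interior in the open stratum of $\tau$. The mapping classes used on different intervals differ by Dehn twists which fix the components of $\tau$.

Take a sequence of counterexamples with $\epsilon\to0$. Their lengths are bounded below, since $\rho_c\leq(2\pi\ell_c)^{1/2}$, and after trimming arcs of length tending to zero we may assume that they are equal. Then $\tau\neq\emptyset$. Pulling back a component of $\tau$ gives curves $c_n$ with $\rho_{c_n}\to0$ uniformly on the $n$-th segment, a contradiction.
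\end{proof}

\section{Weil-Petersson geodesics in the curve graph}\label{curve}

This section proves Theorem \ref{hier} by induction on $\xi(S)$. If $\xi(S)=1$, part (2) is vacuous. Part (1) then holds because $\Tb$ is quasi-isometric to the Farey graph \cite{B03}, which is hyperbolic. So assume that $\xi(S)\geq2$ and that the theorem holds in smaller complexity. By (P1) and convexity of the distance, it suffices to treat segments in $\T$.

Call a segment $I$ \emph{$C$-tame} if $d_Y(x,y)\leq C$ whenever $Y$ is a proper domain and $\rho_{\partial Y}>C$ on the subsegment $[x,y]\subset I$. Call it \emph{$C$-small} if moreover $\diam_S(I)\leq C$. A segment which is a union of $n$ consecutive $C$-tame (or $C$-small) segments is $nC$-tame (or $nC$-small). Segments of length at most one are $2M$-small.

\begin{lemma}\label{piece}
\begin{enumerate}
\item An $R$-piece is $C$-small, with $C$ depending only on $R$.
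\item For every $C$ there is $E(C)$ such that if $[x,y]$ is $C$-tame, $z\in[x,y]$ and $Y$ is proper, then $d_Y(x,z)+d_Y(z,y)\leq d_Y(x,y)+E(C)$. In particular, $d_Y(x,y)\geq\diam_Y[x,y]-2E(C)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Suppose $\rho_c\leq R$ on $I$. If $c$ cuts $Y$, which includes the case $Y=S$, then $\diam_Y(I)\leq2MR+2M$. Otherwise $Y$ lies in a component $W$ of $S-c$. Let $\rho_{\partial Y}>C\geq R$ on $[x,y]\subset I$; then $Y\neq W$. The geodesic joining the projections of $x,y$ to $\Tb_c$ stays within distance $R$ of $[x,y]$. Its $W$-factor is a geodesic in $\overline{\T(W)}$ at distance more than $C-R$ from the stratum of $\partial Y$. If $C$ is large, Theorem \ref{hier}(2) for $W$ and (P1) bound $d_Y(x,y)$ in terms of $R$.

(2) By convexity, the set $J$ of points of $[x,y]$ with $\rho_{\partial Y}\leq C$ is a subsegment or is empty. The at most two components of its complement have $\diam_Y\leq C$. The segment $J$ stays within distance $C$ of a geodesic in $\Tb_{\partial Y}$. Apply Theorem \ref{hier}(1) for $Y$ to the $Y$-factor of that geodesic.
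\end{proof}

Let $K\geq4M$. A segment is \emph{$K$-thin} if each of its subsegments of length at most $D(K)+1$ is a $1$-piece. A proper domain $Y$ is \emph{$K$-large} for a segment $I$ if $\diam_Y(I)>K$. If $I$ is $C$-tame and $C\leq K$, then $\rho_{\partial Y}\leq C$ somewhere on $I$ for every such $Y$.

The \emph{span} of a family of domains is the smallest union $U$ of pairwise disjoint domains which contains all members of the family. A domain disjoint from all members is disjoint from $U$. We have $U=S$ if and only if every curve cuts some member. The sum $\xi(U)$ of the complexities of the components increases strictly under proper inclusion. Let $U_K(I)$ be the span of the $K$-large domains for $I$.

Let $U\supseteq U_K(I)$ be nonempty. Starting at one end of $I$, advance in unit steps until the segment traversed has span $U$, cut there, and repeat. This divides $I$ into consecutive \emph{windows} $I_1,\dots,I_{N+1}$ with $N\geq0$. For $k\leq N$ we have $U_K(I_k)=U$, and $I_k$ is the union of a segment of length at most one and a segment whose span is smaller than $U$. The last window has span smaller than $U$.

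The point of the next lemma is that its constant does not depend on $K$.

\begin{lemma}\label{nofill}
There is a uniform $B\geq4M$ such that for $K\geq B$, every $K$-thin segment $I$ with $U_K(I)\neq S$ is $B$-small.
\end{lemma}
\begin{proof}
We use induction on $\xi(U)$, where $U=U_K(I)$, enlarging $B$ at each step. Suppose $U=\emptyset$. A $1$-piece has $\diam_S\leq4M\leq K$. So by (P2), no $1$-piece in $I$ is longer than $D(K)$. As $I$ is $K$-thin, it is therefore itself a $1$-piece, and Lemma \ref{piece} applies.

Now let $\emptyset\neq U\neq S$ and divide $I$ into windows. By induction they are $B'$-small for a uniform $B'$, and we may assume $K\geq B'$. If $N\leq1$ we are done. Otherwise let $z$ be the common endpoint of $I_k$ and $I_{k+1}$, where $k<N$. We claim that $\rho_{\partial U}(z)\leq R$ for a uniform $R$.

By (P2) it suffices to bound $d_Z(z,\partial U)$ uniformly for all domains $Z$ cut by $\partial U$. Such a $Z$ is not disjoint from $U$, so it is not disjoint from some $K$-large domain $Y$ for $I_k$. It is not contained in $Y$, since $\partial U$ does not cut $Y$. Hence $\partial Y$ cuts $Z$. There is $p\in I_k$ with $\rho_{\partial Y}(p)\leq B'$, and $\partial Y$ is disjoint from $\partial U$. So (P1) gives
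\[d_Z(p,\partial U)\leq MB'+2M.\]
The same bound holds at some $p'\in I_{k+1}$. If $Z=S$, then $d_Z(p,z)\leq B'$. If $Z$ is proper, then $d_Z(p,z)\leq d_Z(p,p')+E(2B')$ by Lemma \ref{piece}. This proves the claim.

Apply the claim for $k=1$ and $k=N-1$. By convexity of $\rho_{\partial U}$, the part of $I$ between $I_1$ and $I_N$ is an $R$-piece. Thus $I$ is the union of three windows and one $R$-piece, and it is uniformly small.
\end{proof}

When the large domains fill $S$ repeatedly, we can extract a chain of them. The use of (P4) along a chain is familiar, for instance from \cite{CLM12}.

\begin{lemma}\label{chain}
There are uniform numbers $B_1$ and $K_0>B_1+M$ with the following property. Let $K\geq K_0$ and let $[x,y]$ be $K$-thin. Then $[x,y]$ is a union of consecutive $B_1$-small segments $J_0,\dots,J_n$, and there are proper domains $Y_1,\dots,Y_n$, such that:
\begin{enumerate}
\item $d_{Y_i}(x,y)\geq K-B_1$, and $\rho_{\partial Y_i}\leq B_1$ somewhere on $J_i$.
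\item Every curve cuts all but at most one of the $Y_i$.
\end{enumerate}
\end{lemma}
\begin{proof}
Divide $[x,y]$ into windows $I_1,\dots,I_{N+1}$ for $U=S$. They are $(B+2M)$-small by Lemma \ref{nofill}. We write \emph{large} for $K$-large and put $e=\xi(S)+1$. A union of $4e+1$ consecutive windows is uniformly tame. So Lemma \ref{piece}(2) and (P1) give a uniform $E_0$ with the following property. Let $Z$ be large for $I_l$, and let $l-2e\leq j<l<k\leq l+2e$. Then
\begin{equation}\label{local}
d_Z(a,b)\geq K-E_0
\end{equation}
whenever $a$ is a point of $I_j$, or is the boundary of a large domain for $I_j$ and cuts $Z$, and $b$ is related to $I_k$ in the same way. We take $K_0>E_0+2M$.

\emph{Claim.} If $j,k\leq N$, $e\leq|k-j|\leq2e$ and $Y$ is large for $I_j$, then $\partial Y$ cuts every large domain for $I_k$.

By symmetry assume $k>j$. For $j<l\leq k$ let $\mathcal Z_l$ be the set of large domains for $I_l$ which are cut by $\partial Y$. It is nonempty because $U_K(I_l)=S$. Suppose that $Z\in\mathcal Z_l$, that $Z'$ is large for $I_{l'}$ with $l<l'\leq k$, and that $Z'$ is not disjoint from $Z$. Then $Z'\in\mathcal Z_{l'}$. This is clear if $Z\subseteq Z'$. Otherwise $\partial Z'$ cuts $Z$, so $d_Z(\partial Y,\partial Z')>M$ by \eqref{local}, and $\partial Y$ crosses $\partial Z'$.

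Let $U_l$ be the span of $\mathcal Z_{j+1}\cup\dots\cup\mathcal Z_l$. If $l<k$ and $U_l\neq S$, then $\partial U_l$ cuts some large domain $Z'$ for $I_{l+1}$. This domain is neither contained in $U_l$ nor disjoint from it. By the previous paragraph it belongs to $\mathcal Z_{l+1}$, so $\xi(U_{l+1})>\xi(U_l)$. Hence $U_{j+e-1}=S$. No domain is disjoint from $S$, and the previous paragraph now gives the claim.

Let $n=\lfloor N/2e\rfloor$ and choose a large domain $Y_i$ for $I_{2ei}$, for $1\leq i\leq n$. Let $J_i$ be the union of the windows $I_l$ with $2ei\leq l<2e(i+1)$. By the claim, (P4) applies to $Y_i,Y_{i+1}$. With the convention $\partial Y_0=x$ and $\partial Y_{n+1}=y$, \eqref{local} gives
\[d_{Y_i}(\partial Y_{i-1},\partial Y_{i+1})\geq K-E_0>2M.\]
If $i<n$ and $d_{Y_i}(x,\partial Y_{i-1})\leq M$, then $d_{Y_i}(x,\partial Y_{i+1})>M$, and (P4) yields $d_{Y_{i+1}}(x,\partial Y_i)\leq M$. So the first inequality holds for all $i$, and symmetrically $d_{Y_i}(y,\partial Y_{i+1})\leq M$. Thus $d_{Y_i}(x,y)\geq K-E_0-2M$. This gives (1) for suitable $B_1$ and $K_0$.

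For (2), let $v$ be a curve which does not cut $Y_i$, where $i<n$. It cuts some large domain $Z$ for the window $I_{2ei+e}$. By the claim, $\partial Y_i$ and $\partial Y_{i+1}$ cut $Z$ as well. If $v$ did not cut $Y_{i+1}$, it would be disjoint from both boundaries. Then $d_Z(\partial Y_i,\partial Y_{i+1})\leq2M$, contrary to \eqref{local}. So $v$ cuts $Y_{i+1}$, and $d_{Y_{i+1}}(v,\partial Y_i)\leq M$. If $i+2\leq n$, it follows that $d_{Y_{i+1}}(v,\partial Y_{i+2})>M$. Hence $v$ cuts $Y_{i+2}$, and $d_{Y_{i+2}}(v,\partial Y_{i+1})\leq M$ by (P4). Continuing, $v$ cuts every $Y_j$ with $j>i$.
\end{proof}

Call $I$ \emph{$C$-straight} if for all $x,y\in I$ the shadow of $[x,y]$ lies in the $C$-neighborhood of every geodesic from $\Upsilon(x)$ to $\Upsilon(y)$. The jumps of a shadow have size at most $2M$. So the Hausdorff distance between the shadow and the geodesic is then at most a number $H=H(C)$. Straightness implies Theorem \ref{hier}(1) for $Y=S$.

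\begin{lemma}\label{tame}
Suppose that $I$ is $C$-straight and that every subsegment $[x,y]$ is $L(d_S(x,y)+1)$-tame. Then $I$ is $C'$-tame, where $C'$ depends only on $C$ and $L$.
\end{lemma}
\begin{proof}
Let $Y$ be proper and let $\rho_{\partial Y}>C'$ on $[x,y]\subset I$. Let $J$ be the smallest closed subsegment of $[x,y]$ containing all points whose shadow is within distance $H+1$ of $\partial Y$. The shadows of its endpoints are a bounded distance apart. So $J$ is $C''$-tame for some $C''=C''(C,L)$, and $\diam_Y(J)\leq C''$ if $C'\geq C''$. For a subsegment of $[x,y]-J$, every vertex of a geodesic joining the shadows of its endpoints cuts $Y$. By (P3), each of the at most two components of $[x,y]-J$ has $\diam_Y\leq M$. With (P1), this bounds $d_Y(x,y)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hier}]
Let $[x,y]\subset\T$ and $r=d_S(x,y)$. Given $K$, choose $\epsilon$ by Lemma \ref{limit} for $D(K)+1$, and cut $[x,y]$ into unit segments. A unit segment which meets $\T_\epsilon$ spends a definite time in $\T_{\epsilon/2}$, and a run of the other unit segments is $K$-thin. So by Proposition \ref{thicktime} there is $L(K)$ with the following property.
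\begin{itemize}
\item[$(*)$] $[x,y]$ is a union of at most $L(K)(r+1)$ consecutive segments, each of which is $K$-thin or has length at most one.
\end{itemize}

\emph{Step 1: Thin segments.} Suppose first that $[x,y]$ is $K_0$-thin, and apply Lemma \ref{chain}. By (P3), a geodesic from $\Upsilon(x)$ to $\Upsilon(y)$ contains for each $i$ a vertex which does not cut $Y_i$. These vertices are distinct, so $n\leq r+1$ and $[x,y]$ is $B_1(r+2)$-small. Moreover, the shadow of each $J_i$ is uniformly close to the geodesic. The same holds for all subsegments. By Lemma \ref{tame}, $K_0$-thin segments are uniformly straight and uniformly tame.

With $(*)$ we obtain a uniform $L$ such that an arbitrary segment $[x,y]$ is $L(r+1)$-tame and is a union of at most $L(r+1)$ uniformly straight segments.

\emph{Step 2: $\diam_S[x,y]$ is bounded in terms of $r$.} Choose $K\geq K_0$ with $K-B_1-2E(L(r+1))>M$, and use $(*)$ for this $K$. Apply Lemma \ref{chain} to one of the $K$-thin segments. By Lemma \ref{piece}(2), its domains satisfy $d_{Y_i}(x,y)>M$. As in Step 1, there are at most $r+1$ of them. So each segment in $(*)$ has $\diam_S$ bounded in terms of $r$, and so does $[x,y]$.

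\emph{Step 3: Every segment is uniformly straight.} Let $\chi(r)$ be the supremum of the distances from $\Upsilon(z)$ to a geodesic $\alpha$ joining $\Upsilon(x)$ and $\Upsilon(y)$, over all $\alpha$ and all $z\in[x,y]$ with $d_S(x,y)\leq r$. It is finite by Step 2.

Both $[x,z]$ and $[z,y]$ are unions of at most $L(r+1)$ uniformly straight segments. By hyperbolicity, geodesics from $\Upsilon(z)$ to $\Upsilon(x)$ and to $\Upsilon(y)$ lie within distance $O(\log(r+2))$ of the respective shadows. Let $w\in\alpha$ be a center of the triangle $\Upsilon(x),\Upsilon(z),\Upsilon(y)$. Then there are $x'\in[x,z]$ and $y'\in[z,y]$ with shadows within distance $a\log(r+2)$ of $w$, where $a$ is uniform. Since $z\in[x',y']$, we get
\[\chi(r)\leq\chi(2a\log(r+2))+3a\log(r+2).\]
It follows that $\chi(r)=o(r)$.

We finish as in the usual proof of the Morse lemma. Fix $[x,y]$ and $\alpha$, and choose $z$ so that the distance $h$ from $\Upsilon(z)$ to $\alpha$ is maximal. Choose $x'\in[x,z]$ with $3h\leq d_S(x',z)\leq3h+2M$, or put $x'=x$ if $d_S(x,z)<3h$. Choose $y'\in[z,y]$ similarly. Then $\Upsilon(z)$ is within distance $\chi(6h+4M)$ of a geodesic from $\Upsilon(x')$ to $\Upsilon(y')$. If $\delta$ is the hyperbolicity constant, that geodesic lies in the $2\delta$-neighborhood of the union of $\alpha$ and two shortest paths from its endpoints to $\alpha$. This union has distance at least $h$ from $\Upsilon(z)$. Hence $h\leq\chi(6h+4M)+2\delta$, and $h$ is uniformly bounded.

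By Steps 1 and 3 and Lemma \ref{tame}, every segment is uniformly tame. This is part (2) of the theorem. Part (1) follows from Step 3 and Lemma \ref{piece}(2).
\end{proof}

\section{Constructing the conjugacy}\label{conj}

The aim of this section is to prove parts (1) and (2) of Theorem \ref{main}.

By Klarreich's theorem \cite{Kl99}, $\partial\C(S)$ is the space of minimal filling laminations. A sequence of curves converges to $\lambda\in\partial\C(S)$ if and only if all its accumulation points in $\PML$ are supported on $\lambda$. By a \emph{ray} we mean an infinite geodesic ray in $\T$. If its shadow converges to $\lambda$, then $\lambda$ is its ending lamination in the sense of \cite{BMM10}. By Theorem \ref{hier}, every unbounded shadow of a ray converges, and the two ends of a biinfinite geodesic cannot converge to the same point. Call a measured lamination \emph{filling} if its support $|\mu|$ is minimal and filling.

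\begin{lemma}\label{ending}
If $\mu$ is filling and has bounded length along a ray $r$, then the shadow of $r$ converges to $|\mu|$. Conversely, if the shadow converges to $\lambda$, then some measured lamination $\mu\neq0$ has bounded length along $r$, and every such $\mu$ is supported on $\lambda$.
\end{lemma}
\begin{proof}
Let $t_n\to\infty$ and $c_n=\Upsilon(r(t_n))$. No curve $c$ occurs infinitely often in this sequence. In the second case this is clear. In the first case it holds because $\ell_c$ would be bounded along $r$ by convexity, while $\ell_\mu+\ell_c$ is proper \cite{K92}. So $\ell_{c_n}(r(0))\to\infty$. Let $\nu$ be an accumulation point of $c_n/\ell_{c_n}(r(0))$. By convexity, $\ell_\nu\leq1$ along $r$. If $\ell_\mu$ is bounded along $r$, the collar lemma bounds the intersection numbers $i(c_n,\mu)$, and so $i(\nu,\mu)=0$. Both assertions now follow from Klarreich's theorem.
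\end{proof}

For filling $\mu$ and $s>0$, put $A_s=\{\ell_\mu\leq s\}\subset\T$. This set is convex, and by the collar lemma it is closed in $\Tb$. So it is a proper ${\rm CAT}(0)$ space. It is nonempty, as $\ell_\mu$ tends to zero along a Teichm\"uller ray, and it is unbounded because $\bigcap_sA_s=\emptyset$. Its boundary at infinity $F_\mu\subset\partial_\infty\Tb$ is compact and nonempty. By convexity of $\ell_\mu$, it consists of the endpoints of the rays along which $\ell_\mu$ is bounded, and $\ell_\mu$ decreases along every ray with endpoint in $F_\mu$. Fix a basepoint $o\in\T$.

\begin{lemma}\label{bounded}
Suppose that $\Upsilon(x_n)$ and $\Upsilon(y_n)$ converge to distinct points of $\partial\C(S)$. Then the segments $[x_n,y_n]$ meet a common bounded subset of $\Tb$.
\end{lemma}
\begin{proof}
By Theorem \ref{hier} and hyperbolicity, there are $k$ and $z_n\in[x_n,y_n]$ with $d_S(o,z_n)\leq k$. Choose $N$ so that for $n\geq N$, geodesics from $\Upsilon(x_N)$ to $\Upsilon(x_n)$ and from $\Upsilon(y_N)$ to $\Upsilon(y_n)$ have distance more than $k+2$ from $\Upsilon(o)$. Let $Y$ be proper with $d_Y(o,z_n)>M$. By (P3), some curve within distance $k$ of $\Upsilon(o)$ does not cut $Y$. So all vertices of the two geodesics cut $Y$, and $d_Y(x_N,x_n),d_Y(y_N,y_n)\leq M$. Theorem \ref{hier}(1) gives
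\[d_Y(o,z_n)\leq d_Y(o,x_n)+d_Y(x_n,y_n)+C\leq d_Y(o,x_N)+d_Y(x_N,y_N)+3M+C.\]
By (P1) this is bounded independently of $Y$ and $n$. Now apply (P2).
\end{proof}

\begin{proposition}\label{visible}
Let $\mu^\pm$ be filling with distinct supports, and let $\eta^\pm\in F_{\mu^\pm}$. There is a unique biinfinite geodesic from $\eta^-$ to $\eta^+$, and it lies in $\T$.
\end{proposition}
\begin{proof}
Let $r^\pm$ be the rays from $o$ to $\eta^\pm$, with Busemann functions $b^\pm$. The functions $h_n=d(\cdot,r^+(n))+d(\cdot,r^-(n))-2n$ decrease to the convex function $h=b^++b^-$. They are minimal on $[r^-(n),r^+(n)]$. By Lemma \ref{bounded} we can choose minimum points $z_n$ which form a bounded sequence. Since $h(z_n)\leq h_n(z_n)\leq h_n(x)$ for every $x$, this is a minimizing sequence for $h$. In a complete ${\rm CAT}(0)$ space, nested nonempty bounded closed convex sets have a common point. So $h$ attains its minimum at some point $z$.

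Along the ray from $z$ to $\eta^+$ the function $b^+$ decreases with unit speed, so $b^-$ increases with unit speed. Hence the rays from $z$ to $\eta^\pm$ form a geodesic. Its shadow is unbounded, so it does not lie in a boundary stratum. It is unique by the flat strip theorem \cite{BH99} and negative curvature.
\end{proof}

As Theorem \ref{sharp} shows, $F_\mu$ need not be a point. We select a point of it as the direction of steepest descent of a convex function. This device appears in \cite{KLM09,CL10}.

\begin{lemma}\label{center}
There is a $\Mod(S)$-equivariant Borel map which assigns to each projective class of filling measured laminations $\mu$ a point $\eta(\mu)\in F_\mu$.
\end{lemma}
\begin{proof}
Scale $\mu$ so that $\ell_\mu(o)=1$, and put
\[f(x)=\limsup_{s\to0}\bigl(d(x,A_s)-d(o,A_s)\bigr).\]
This function is convex and $1$-Lipschitz. It does not depend on the scaling, and a change of basepoint alters it by a bounded amount. So the slope $\lim_{t\to\infty}f(r(t))/t$ of a ray $r$ defines an equivariant function of $[\mu]$ and $r(\infty)\in F_\mu$. For rays from $o$ the limit is a supremum, so the slope is lower semicontinuous on $F_\mu$. We show that its minimum is negative and is attained only once.

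Let $x\in A_1$. For $s\leq\ell_\mu(x)/2$ let $u_s$ be the unit vector at $x$ pointing to the nearest point of $A_s$. Then $d\ell_\mu(u_s)<0$. As the sets $A_s$ are nested, $\langle u_s,u_{s'}\rangle\geq0$, as in the proof of Lemma \ref{nested}. Let $v$ be the sum of a maximal family of these vectors with mutual angles at least $\pi/3$. Then $|v|\leq k$ for a uniform $k$, $d\ell_\mu(v)<0$, and $\langle v,u_s\rangle\geq1/2$ for all $s$. Comparing with the distance to the point $\exp(bu_s)$, for a small fixed $b$, we get
\[d(\exp(tv),A_s)-d(x,A_s)\leq-t/2+O(t^2)\]
uniformly in $s$. So we can move from $x$ within $A_1$ and decrease $f$ at rate at least $1/2k$. Therefore $f+d(o,\cdot)/4k$ has no minimum on the proper space $A_1$, and the set where it is nonpositive is unbounded. By convexity, a limit of segments from $o$ to points of this set is a ray of slope at most $-1/4k$.

Suppose two distinct rays $r,r'$ from $o$ have the minimal slope $a<0$. The midpoint of $[r(t),r'(t)]$ lies in $A_1$ and satisfies $f\leq at$. By the ${\rm CAT}(0)$ inequality its distance from $o$ is at most $\theta t$ for $t\geq1$, with a fixed $\theta<1$. A limit of the segments from $o$ to these midpoints has slope at most $a/\theta<a$, a contradiction.

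Let $\eta(\mu)$ be the minimum point. The distance $d(x,A_s)$ is Borel in $\mu$ and convex in $s$. So the $\limsup$ may be taken over rational $s$, and the slope is a Borel function. Its sublevel sets have compact sections over each $\mu$. By the Arsenin-Kunugui theorem the minimal slope is Borel in $\mu$. Hence $\eta$ has Borel graph, and it is Borel.
\end{proof}

For $q\in\tilde\Q(S)$ let $q^+,q^-$ be the vertical and horizontal measured laminations. Thus $i(q^+,q^-)=1$, and $\Phi^t_\T$ multiplies $q^\pm$ by $e^{\pm t}$. Let $\tilde{\mathcal G}\subset\tilde\Q_{WP}(S)$ be the set of $v$ whose geodesic $\gamma_v$ is biinfinite and has a shadow which converges in both directions to uniquely ergodic laminations. Define
\[\Xi:\tilde{\mathcal G}\to\tilde\E\]
by requiring that for $q=\Xi(v)$ the laminations $q^\pm$ be supported on the forward and backward ending laminations and have equal lengths at $\gamma_v(0)$. The map $\Xi$ is equivariant, and
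\begin{equation}\label{time}
\Xi(\Phi^t_{WP}v)=\Phi_\T^{\omega(v,t)}\Xi(v),\qquad\omega(v,t)=\frac12\log\frac{\ell_{q^-}(\gamma_v(t))}{\ell_{q^+}(\gamma_v(t))}.
\end{equation}
By Lemma \ref{ending} and strict convexity, $\ell_{q^+}$ has negative derivative along $\gamma_v$, and $\ell_{q^-}$ has positive derivative. Each is unbounded in the direction in which it grows. So $\omega(v,\cdot)$ is an increasing diffeomorphism of $\mathbb R$.

\begin{proposition}\label{proper}
The map $\Xi$ is continuous and onto. If $\Xi(v_n)\to q\in\tilde\E$, then a subsequence of $(v_n)$ converges to a point of $\Xi^{-1}(q)$.
\end{proposition}
\begin{proof}
Surjectivity follows from Proposition \ref{visible}. Let $v_n\to v$ in $\tilde{\mathcal G}$, and normalize $\Xi(v_n)^+$ to have length one at $o$. Any accumulation point has nonincreasing length along $\gamma_v$. By Lemma \ref{ending} and unique ergodicity it is a multiple of $\Xi(v)^+$. The same holds in the backward direction, so $\Xi$ is continuous.

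Now let $q_n=\Xi(v_n)\to q$, and let $\gamma_n=\gamma_{v_n}$ have endpoints $\eta_n^\pm\in F_{q_n^\pm}$. Pass to a subsequence so that the directions from $o$ to $\eta_n^\pm$ converge. The length of $q^\pm$ is nonincreasing along the limit geodesics. So these are rays, and $\eta_n^\pm\to\eta^\pm\in F_{q^\pm}$. Let $\gamma$ be the geodesic from $\eta^-$ to $\eta^+$.

Apply Lemma \ref{bounded} to points far out on $\gamma_n$. It gives $R$ with $d(\gamma(0),\gamma_n)\leq R$ for all $n$. The rays from $\gamma(0)$ to $\eta_n^\pm$ then stay within distance $R$ of $\gamma_n$, and they converge to the two halves of $\gamma$. So the convex functions $f_n(t)=d(\gamma(t),\gamma_n)$ subconverge to a bounded convex function on $\mathbb R$, which is a constant. Thus $f_n'\to0$ locally uniformly, and Lemma \ref{riccati} forces the constant to be zero. Hence $\gamma_n\to\gamma$ after shifting parameters. The points where $\ell_{q_n^+}=\ell_{q_n^-}$ converge to the point where $\ell_{q^+}=\ell_{q^-}$, by strict monotonicity of the ratio.
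\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(1),(2)]
For $q\in\tilde\E$ let $\Lambda(q)$ be the point of $\Xi^{-1}(q)$ on the geodesic from $\eta(q^-)$ to $\eta(q^+)$. The map $\Lambda$ is equivariant, has Borel graph, and satisfies $\Xi\circ\Lambda={\rm id}$. By \eqref{time} it descends to a Borel conjugacy. This is (1).

Let $v$ be a lift of a birecurrent point of $\Phi^t_{WP}$. Both halves of $\gamma_v$ spend infinite time in some $\T_\epsilon$. By Proposition \ref{thicktime} their shadows are unbounded, so they converge to distinct laminations $\lambda^\pm$. Choose measures $\mu^\pm$ on $\lambda^\pm$ as in Lemma \ref{ending}. Let $q_t$ be the area one differential whose laminations are multiples of $\mu^\pm$ and have equal lengths at $\gamma_v(t)$. As in \eqref{time}, $q_t$ runs through a full Teichm\"uller orbit.

Choose $t_n\to\infty$ and $g_n\in\Mod(S)$ with $g_n\Phi_{WP}^{t_n}v\to v$. Projective accumulation points of $g_n\mu^+$ and $g_n\mu^-$ have nonincreasing and nondecreasing length along $\gamma_v$, respectively. By Lemma \ref{ending} they are supported on $\lambda^+$ and $\lambda^-$. Hence $g_nq_{t_n}$ subconverges in $\tilde\Q(S)$, and Masur's criterion shows that $\lambda^+$ is uniquely ergodic. The same holds for $\lambda^-$. So $v\in\tilde{\mathcal G}$, and by continuity $\Xi(v)$ projects to a birecurrent point.

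Conversely, let $q$ be a lift of a birecurrent point of $\Phi^t_\T$. Then $q\in\tilde\E$ by Masur's criterion. Let $v\in\Xi^{-1}(q)$. By \eqref{time} there are $t_n\to\infty$ and $g_n$ with $\Xi(g_n\Phi_{WP}^{t_n}v)\to q$. By Proposition \ref{proper}, $g_n\Phi_{WP}^{t_n}v$ subconverges to a point of $\Xi^{-1}(q)$. The same is true backwards, so both halves of $\gamma_v$ return to a thick part infinitely often. By \cite[Theorem 1.1]{BMM10}, a ray with this property is asymptotic to every ray with the same ending lamination. Therefore $\Xi^{-1}(q)=\{v\}$, and $v$ projects to a birecurrent point. Proposition \ref{proper} also shows that $\Lambda$ is continuous at $q$. This proves (2).
\end{proof}

\section{Failure of continuity}\label{discont}

In this section $S$ is closed of genus at least three, and we prove Theorem \ref{sharp}. The construction uses Dehn twists, which move laminations a great deal but move points of $\Tb$ by a bounded amount. Indeed, the twist $T$ about a curve $a$ fixes $\Tb_a$ pointwise, so
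\begin{equation}\label{twist}
d(o,T^ko)\leq2\rho_a(o)\quad\text{for all }k.
\end{equation}

A \emph{configuration} consists of a one-holed torus $Y\subset S$, its complement $X$, and mapping classes $\phi,\psi$ which are supported in $X,Y$, respectively, and are pseudo-Anosov there. Let $\lambda,\nu$ be their attracting measured laminations. They have axes in the two factors of $\Tb_{\partial Y}$, with distinct attracting endpoints $\eta,\zeta\in\partial_\infty\Tb$. The length of $\lambda$ is nonincreasing along the ray from $o$ to $\eta$. To see this, take a curve $b\subset X$, apply convexity to $\ell_{\phi^nb}$ on $[o,\phi^no]$, and pass to the limit. The same holds for $\nu$ and $\zeta$.

For a measured lamination $\mu$, let $\mathcal N(\mu)\subset\PML$ be the set of classes which have zero intersection with $\mu$. Thus $\mathcal N(\lambda)$ consists of the sums of a multiple of $\lambda$ and a lamination in $Y\cup\partial Y$.

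\begin{lemma}\label{step}
For every configuration there is another one, with data $\hat\lambda,\hat\eta,\hat\zeta$, such that $\hat\eta$ is arbitrarily close to $\zeta$, $\hat\zeta$ is arbitrarily close to $\eta$, and $\mathcal N(\hat\lambda)$ lies in an arbitrarily small neighborhood of $[\lambda]$.
\end{lemma}
\begin{proof}
Choose a configuration $X',Y',\phi',\psi'$ with $Y'\subset X$, so that $Y\subset X'$. Choose a curve $a\subset X$ far from $\partial Y'$ in $\C(X)$. It intersects every element of $\mathcal N(\lambda')$. Let $T$ be the Dehn twist about $a$. We move the primed configuration by $h=\phi^nT^k\psi^l$, choosing first $n$, then $l$, then $k$ large.

Since $\psi$ commutes with $\psi'$, we have $h\zeta'=\phi^nT^k\zeta'$. Work in $\overline{\T(X)}$, and let $\gamma$ be the axis of $\phi$. The point $\zeta'$ is the endpoint of a geodesic in the stratum of $\partial Y'$. The images of this geodesic under the powers of $T$ have uniformly bounded shadow in $\C(X)$. By Corollary \ref{follow} for $X$, the ray from $\phi^{-n}\gamma(0)$ to $T^k\zeta'$ passes within a distance of $\gamma(0)$ which is bounded independently of $n$ and $k$. Applying $\phi^n$, we see that $h\zeta'\to\eta$ as $n\to\infty$, uniformly in $k,l$. Fix $n$ so large that $h\zeta'$ is close to $\eta$ and $[\phi^na]$ is close to $[\lambda]$.

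Next work in $\overline{\T(X')}$, and let $\gamma'$ be the axis of $\phi'$. The points $\psi^{-l}\gamma'(0)$ have bounded shadow in $\C(X')$, since $\psi$ fixes $\partial Y$. By Corollary \ref{follow}, the ray from $\psi^{-l}\gamma'(0)$ to $\eta'$ passes within bounded distance of $\gamma'(0)$. Applying $\psi^l$ gives $\psi^l\eta'\to\zeta$. The class $\phi^nT^k$ fixes $\zeta$, and by \eqref{twist} it moves $o$ by a distance bounded independently of $k$. So $h\eta'\to\zeta$ as $l\to\infty$, uniformly in $k$. Fix $l$ large.

Every element of the compact set $\psi^l\mathcal N(\lambda')$ intersects $a$. Hence $h\mathcal N(\lambda')$ converges to the point $[\phi^na]$ as $k\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
Identify a point at infinity with its direction at $o$. Take disjoint compact neighborhoods $V,V'$, in the unit sphere at $o$, of the two points at infinity of some configuration. We choose inductively configurations with data $\lambda_j,\nu_j,\eta_j,\zeta_j$, and nested compact neighborhoods $N_j$ of $[\lambda_j]$, with the following properties.
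\begin{enumerate}
\item One of $\eta_j,\zeta_j$ lies in the interior of $V$, and the other in the interior of $V'$.
\item $\mathcal N(\lambda_{j+1})$ lies in the interior of $N_j$ and has diameter at most $1/j$, for a fixed metric on $\PML$.
\item For $[\mu]\in N_j$, the set $\mathcal N(\mu)$ lies in the $1/j$-neighborhood of $\mathcal N(\lambda_j)$.
\end{enumerate}
Lemma \ref{step} provides (1) and (2). Property (3) holds for small $N_j$ by continuity of the intersection form.

Let $[\mu]\in\bigcap_jN_j$. Then $\mathcal N(\mu)=\{[\mu]\}$, so $\mu$ is filling and uniquely ergodic. Both $[\lambda_j]$ and $[\nu_j]$ converge to $[\mu]$. So $\ell_\mu$ is nonincreasing along the geodesic in any limit direction of the $\eta_j$ or the $\zeta_j$. This gives points $\theta_1\in F_\mu\cap V$ and $\theta_2\in F_\mu\cap V'$, and proves the first assertion.

Attracting fixed points of pseudo-Anosov classes are dense in $\partial_\infty\Tb$ \cite[Section 4]{H10}. Let $\theta_{i,n}\to\theta_i$ be such points, with laminations $\mu_{i,n}$. Lemma \ref{ending} gives $[\mu_{i,n}]\to[\mu]$. Fix $q\in\tilde\E$ with $[q^+]=[\mu]$, and choose $q_{i,n}\to q$ in $\tilde\E$ with $[q_{i,n}^+]=[\mu_{i,n}]$. By \cite[Theorem 1.1]{BMM10}, a map which preserves ending laminations sends $q_{i,n}$ to a geodesic with forward endpoint $\theta_{i,n}$. If the map were continuous, the forward endpoint of the image of $q$ would be both $\theta_1$ and $\theta_2$.
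\end{proof}

\section{Invariant measures}\label{meas}

We turn to part (3) of Theorem \ref{main}. The function
\[\beta(v)=\partial_t\omega(v,0)\]
is positive and invariant under $\Mod(S)$. It is continuous by Proposition \ref{proper}, since a limit of differentiable convex functions to a differentiable function is also a limit of the derivatives. By Theorem \ref{main}(2) and \eqref{time}, $\Xi$ identifies the Teichm\"uller flow on its birecurrent set with the time change of $\Phi^t_{WP}$ given by $\beta$. So $\nu\mapsto\Xi_*(\beta\nu)$ is a bijection between the $\sigma$-finite invariant measures on the two birecurrent sets.

Every invariant probability measure is carried by the birecurrent set. The map $\Theta$ of \cite[Section 7]{H15} transports a measure along the same correspondence of geodesics and then normalizes it. So it is the inverse of our bijection up to normalization, and
\begin{equation}\label{image}
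\nu\text{ is in the image of }\Theta\quad\Longleftrightarrow\quad\int\beta\,d\nu<\infty.
\end{equation}
For ergodic $\nu$ such a criterion appears in \cite[Section 8]{H15}. If $\nu$ is the probability measure on the periodic orbit of a pseudo-Anosov class, then $\int\beta\,d\nu$ is the ratio of its Teichm\"uller and Weil-Petersson translation lengths. We call such measures \emph{periodic}.

\begin{lemma}\label{periodic}
Every convex combination of periodic measures is a limit of periodic measures $\nu_n$ with $\int\beta\,d\nu_n\to\infty$.
\end{lemma}
\begin{proof}
Let the combination have weights $w_1,\dots,w_r>0$. Let it be carried by pseudo-Anosov classes $\phi_j$ with axes $\gamma_j$ and Weil-Petersson translation lengths $a_j$. Fix a curve $c$, with Dehn twist $T$. For large $N$ put $n_j=\lfloor Nw_j/a_j\rfloor$ and
\[\psi=\phi_1^{n_1}T^k\phi_2^{n_2}T^k\cdots\phi_r^{n_r}T^k.\]
Below, $O(1)$ is independent of $N$ and $k$. By \eqref{twist}, $d(o,\psi o)\leq N+O(1)$.

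Extend $\phi_j,n_j,\gamma_j,a_j,w_j$ periodically in $j$. Put $h_0=1$, $h_j=h_{j-1}\phi_j^{n_j}T^k$ and $c_j=h_jc$, for $j\in\mathbb Z$. The distances $d_S(c_{j-1},c_j)$ tend to infinity with $N$. For fixed $N$, the relative twisting of $c_{j-1}$ and $c_{j+1}$ about $c_j$ tends to infinity with $k$. So for $k\geq k(N)$, (P3) for annuli shows that geodesics from $c_{j-1}$ to $c_{j+1}$ pass within distance one of $c_j$. By hyperbolicity, the broken geodesic through the $c_j$ is a uniform quasi-geodesic. It is translated by $\psi$, which is therefore pseudo-Anosov.

By Theorem \ref{hier}, the axis of $\psi$ contains points $z_j$, in this order, with $d_S(z_j,c_j)=O(1)$ and $z_{j+r}=\psi z_j$. The endpoints of $h_{j-1}\gamma_j[0,n_ja_j]$ have shadows within distance $O(1)$ of $c_{j-1}$ and $c_j$. By Corollary \ref{follow}, for each small $\epsilon$ the segment $[z_{j-1},z_j]$ follows $h_{j-1}\gamma_j$ within distance $\epsilon$ for a time $Nw_j-O_\epsilon(1)$. The period of $\psi$ is at most $N+O(1)$. So the periodic measure of $\psi$ converges to the given combination as $N\to\infty$, uniformly in $k\geq k(N)$.

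It remains to see that for fixed $N$ the Teichm\"uller translation length of $\psi$ tends to infinity with $k$. Beyond $c_1$ and before $c_{-1}$ the broken geodesic stays far from $c_0$. So by (P3), the relative twisting about $c_0$ of the two laminations of $\psi$ tends to infinity. But only finitely many pseudo-Anosov conjugacy classes have translation length below a given bound, and for each of them the relative twisting about all curves is bounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(3)]
We follow the Baire category scheme of \cite{CS10}. The birecurrent set is a $G_\delta$ subset of $\Q_{WP}(S)$, and the flow on it is complete and continuous. So the invariant probability measures form a Polish space, in which the ergodic measures form a $G_\delta$. By \cite{H10}, every ergodic measure is a limit of periodic measures. By ergodic decomposition, convex combinations of periodic measures are therefore dense. Lemma \ref{periodic} now shows that the ergodic measures are dense, and that so is each of the sets $\{\nu\mid\int\beta\,d\nu>n\}$. These sets are open, because $\beta$ is positive and continuous on the birecurrent set. The assertion follows from Baire's theorem and \eqref{image}.
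\end{proof}

\section{The Liouville measure}\label{liou}

We prove part (4) of Theorem \ref{main} by comparing word length with progress in the curve graph. The idea of distinguishing the two measures by twisting is due to Gadre \cite{G20} in the case of the modular surface.

We use the following theorem of Gadre, Maher and Tiozzo \cite{GMT17}. Consider the Teichm\"uller ray from $o$ towards a point of $\PML$, and let $g_to$ be an orbit point closest to its point at time $t$. For Lebesgue almost every point of $\PML$, the ratio $|g_t|/d_S(o,g_to)$ tends to infinity as $t\to\infty$ through times at which the ray is in a fixed, sufficiently large thick part. Here $|\cdot|$ is word length in $\Mod(S)$.

\begin{proof}[Proof of Theorem \ref{main}(4)]
Let $s(x)$ be the minimum of $1$ and the systole of $x$. We need three known estimates. First, the Teichm\"uller norm is at most a uniform multiple of $s^{-1/2}$ times the Weil-Petersson norm \cite{BW21}. Second, if $x,y$ have Teichm\"uller distance at most one, then $s(x)$ and $s(y)$ are comparable, and their short markings are at distance $O(1/s(x))$ in the marking graph. This follows from Rafi's distance formula \cite{R07}: all subsurface projections are bounded, except for twisting of size $O(1/\ell_c)$ about short curves $c$. Third, the set $\{s\leq\epsilon\}$ in moduli space has Weil-Petersson volume $O(\epsilon^2)$, by Wolpert's formula for the volume form in Fenchel-Nielsen coordinates. In particular, $s^{-3/2}$ is integrable.

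Let $v$ be a lift of a typical point for the Liouville measure, which is ergodic \cite{BMW12}. Choose $t_n\to\infty$ and $g_n$ with $g_n^{-1}\Phi_{WP}^{t_n}v\to v$. Cut $\gamma_v[0,t_n]$ into arcs of Teichm\"uller length one. The first two estimates and the Birkhoff theorem give
\[|g_n|\leq C\int_0^{t_n}s(\gamma_v(t))^{-3/2}\,dt+C=O(t_n).\]
On the other hand, $\gamma_v$ spends a positive proportion of time in a thick part. So Proposition \ref{thicktime} gives $d_S(o,g_no)\geq ct_n$ for large $n$ and some $c>0$. Thus $|g_n|/d_S(o,g_no)$ is bounded.

By continuity of $\Xi$, the points $g_no$ lie within bounded Teichm\"uller distance of the forward Teichm\"uller ray of $\Xi(v)$. Teichm\"uller rays with the same uniquely ergodic vertical lamination stay a bounded distance apart \cite{M80}. Hence the forward ending laminations of Liouville typical points lie in the Lebesgue null set on which the theorem of \cite{GMT17} fails. For the Masur-Veech measure, and therefore for its image under $\Theta$, the forward lamination is distributed in the Lebesgue class. So the two measures are mutually singular.
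\end{proof}

\end{document}
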